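\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\mfa}{\mathfrak{a}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[K\"ahler--Einstein metrics along log canonical centers]{K\"ahler--Einstein metrics along \\ log canonical centers}
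\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The K\"ahler--Einstein potential of a log canonical variety with ample canonical class tends to $-\infty$ along the non-klt locus. We determine the rate. Each log canonical center carries an integer exponent, namely its codimension plus the largest number of log canonical places that meet over it. This gives the optimal form of an estimate of Di Nezza, Guedj and Guenancia. We deduce that the metric is complete at every isolated log canonical singularity that is not klt, which Datar, Fu and Song proved in dimension two and for smoothable singularities.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety of dimension $n\ge2$ with log canonical (lc) singularities. If $K_X$ is ample, then the regular locus of $X$ carries a canonical K\"ahler--Einstein metric, by Berman and Guenancia \cite{BG}. Datar, Fu and Song \cite{DFS} constructed such metrics near any isolated lc singularity. The potential is locally bounded on the klt locus and unbounded along the non-klt locus, where the metric is expected to have a complete end, as on a Baily--Borel compactification. This has been studied in \cite{GW,So,SSW,DGG,DFS,FHJ}, among other places. The purpose of this paper is to compute the singularity of the potential and to prove the expected completeness at isolated singularities.

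We treat the global and the local case together. Let $X\subset\PP^M$ be a normal projective lc variety, with singular locus $\Sigma$ and non-klt locus $N\subset\Sigma$. We assume $N\neq\emptyset$. Let $U\subset X$ be a connected open set containing $\Sigma$, in the classical topology, and fix an isomorphism $\OO(1)\cong\OO(mK_X)$ near $\overline U$. The homogeneous coordinates then become pluricanonical forms $\sigma_j$. Put
\[
\theta=\tfrac1m\,dd^c\log\sum|\sigma_j|^2,\qquad \mu=\Big(\sum|\sigma_j|^2\Big)^{1/m}.
\]
Thus $\theta$ is a multiple of the Fubini--Study form on $X$, and $\mu$ is a volume form on $\overline U\setminus\Sigma$. The two cases of interest are:
\begin{itemize}
\item[(G)] $K_X$ is ample and $U=X$;
\item[(L)] $\Sigma$ is one point and $U$ is a small neighborhood of it.
\end{itemize}
Every isolated lc germ occurs in (L): algebraize it \cite{Ar}, compactify, and resolve the other singularities. For a subvariety $A\subset X$, let $r_A\ge1$ be a function comparable to $1+|\log\dist_\theta(\cdot,A)|$. We fix a choice in Section 2.

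\begin{definition}\label{def}
A \emph{K\"ahler--Einstein potential} is a $\theta$-psh function $\vp$ near $\overline U$, smooth off $\Sigma$, such that $\omega=\theta+dd^c\vp$ satisfies $\omega^n=e^\vp\mu$ off $\Sigma$, and
\begin{itemize}
\item[(a)] $\vp\ge-\ep r_N-C_\ep$ for every $\ep>0$;
\item[(b)] $\omega\le Ce^{Cr_\Sigma}\theta$ for some $C$.
\end{itemize}
\end{definition}

The equation gives $\mathrm{Ric}\,\omega=-\omega$. The potentials of \cite{BG} in case (G), and of \cite{DFS} in case (L), have both properties. For (a), see \cite{So,DGG} and \cite{DFS}. Property (b) is the Laplacian estimate by which smoothness off $\Sigma$ is proved in \cite[Section 4]{BG} and \cite{DFS}. We use it only in Theorem \ref{main2}(2).

In fact Di Nezza, Guedj and Guenancia \cite{DGG} proved in case (G) that
\begin{equation}\label{dgg}
\vp\ge-(n+\nu+\ep)\log r_N-C_\ep ,
\end{equation}
where $\nu$ is the largest number of lc places meeting on a log resolution. In case (L), \cite{DFS} gives a bound of the same type and shows that $\vp\to-\infty$.

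\medskip
\noindent\textbf{Question.} \emph{What is the optimal exponent in \eqref{dgg}, and is there a matching upper bound? Is $\omega$ complete at every isolated lc singularity that is not klt?}
\medskip

Completeness is proved in \cite{DFS} when $n=2$ or the singularity is smoothable; see \cite{SSW} for smoothable stable varieties. As far as we know, the general case has remained open, and sharp two-sided bounds were known only in the presence of an explicit model metric, as in \cite{GW,DFS,FHJ}.

Our approach comes from D.~Kim's study \cite{K} of the Ohsawa measure in $L^2$ extension theory. That measure is a limit of integrals over tubes around an lc center. Kim computes it on the lc places and uses their connectedness to show that it is infinite whenever a maximal center has more than one place. The measure $\mu$ concentrates on lc places in the same way, and a K\"ahler--Einstein potential has to compensate for the divergence.

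For an lc center $Z$, let $\nu(Z)$ be the largest number of lc places, on any log resolution, whose intersection has a component with image $Z$. Put
\[
\kappa(Z)=\codim Z+\nu(Z).
\]

\begin{theorem}\label{main1}
Let $\vp$ be a K\"ahler--Einstein potential and let $\kappa=\max_Z\kappa(Z)$, where $Z$ runs over the lc centers. Then
\[
-\kappa\log r_N-C\ \le\ \vp\ \le\ -\max_Z\big(\kappa(Z)\log r_Z\big)+C .
\]
In particular, the lower bound fails for every exponent smaller than $\kappa$.
\end{theorem}

Since $\kappa\le n+\nu$, this removes the $\ep$ in \eqref{dgg} and finds the optimal exponent for every $X$. Next we turn to the metric.

\begin{theorem}\label{main2}
Let $x\in X$ be a point that lies on exactly one lc center $Z$. In a neighborhood of $x$:
\begin{enumerate}
\item $\vp=-\kappa(Z)\log r_Z+O(1)$;
\item $\omega\ge C^{-1}\theta$ and $|d\vp|_\omega\le C$ off $\Sigma$.
\end{enumerate}
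Consequently, every path in $U\setminus\Sigma$ that converges to $x$ has infinite length.
\end{theorem}

This applies to a dense Zariski open subset of $N$. No smoothability is assumed, and $X$ may have klt singularities arbitrarily close to $x$. The following corollary answers the second half of the Question.

\begin{corollary}\label{complete}
Suppose that the lc centers are pairwise disjoint, and fix $p_0\in U\setminus\Sigma$. Then
\[
\dist_\omega(p_0,p)\ge C^{-1}\log r_N(p)-C\qquad(p\in U\setminus\Sigma).
\]
In particular, in case (L) the metric is complete at the singular point, and $\vp=-(n+\nu)\log r_N+O(1)$.
\end{corollary}

Kim's dichotomy takes the following form.

\begin{corollary}\label{unique}
Let $Z$ be a maximal lc center of codimension $c$. Then $\vp=-(c+1)\log r_Z+O(1)$ near a general point of $Z$ if and only if $Z$ has a unique lc place. Otherwise the exponent is at least $c+2$.
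\end{corollary}

At points where two lc centers meet we obtain the bounds of Theorem \ref{main1}, but we do not prove completeness.

The exponent has a simple origin. At depth $r_Z\approx R$, the lc places carry $\mu$-measure $R^{\nu(Z)}$, while an intersection number limits the K\"ahler--Einstein volume to $R^{-\codim Z}$. For the upper bound we make this pointwise on a model that extracts one lc place. For the lower bound we construct subsolutions at each depth, using an estimate related to Y.~Li's uniform Skoda inequality \cite{Li}. The gradient bound is a Chern--Lu and Cheng--Yau type argument, which works because the two bounds match. The use of cutoff functions to apply it across $\Sigma$ is adapted from work on klt spaces by Chen, Chiu, Hallgren, Sz\'ekelyhidi, T\^o and Tosatti \cite{CCH}.

Section 2 collects the facts on lc centers that we need. Section 3 contains three estimates on tubes. The main results are proved in Section 4.

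\section{Log canonical centers}

We use the following conventions.
\begin{itemize}
\item $dd^c=i\partial\bar\partial$ and $\MA(u)=(\theta+dd^cu)^n$. Lebesgue measure in local coordinates is $d\lambda$.
\item $C$ is a large constant that may change from line to line. It never depends on the parameters $R,T,\ep$.
\item For a subvariety $A$, take an ideal with cosupport $A$ and global generators $s_j$ of an ample twist of it. Put $r_A=C-\lambda_0\log\sum|s_j|^2$, with $\lambda_0>0$ small, so that
\begin{equation}\label{ra}
r_A\ge1,\qquad dd^c(-r_A)\ge-\theta/(8n).
\end{equation}
Different choices give comparable functions, so $\log r_A$ is well defined up to $O(1)$. We set $r_\emptyset=1$.
\end{itemize}

\subsection{Log canonical places}
Let $\pi:Y\to X$ be a log resolution, and write $K_Y+\sum(1-a_i)E_i=\pi^*K_X$ with $a_i\ge0$. If $z_i$ are local equations of the $E_i$, then
\begin{equation}\label{mu}
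\pi^*\mu\asymp\prod|z_i|^{2a_i-2}\,d\lambda .
\end{equation}
The divisors with $a_i=0$ are the \emph{lc places}; we identify a divisor with its strict transforms. Their images are the \emph{lc centers}. These are finite in number and their union is $N$. The components of $N$ are the \emph{maximal} lc centers.

An \emph{lc stratum} is an irreducible component $S$ of an intersection of lc places on $Y$. Blowing up $S$ produces an lc place, so $\pi(S)$ is an lc center. Thus $\nu(Z)$ is the largest codimension of an lc stratum with image $Z$. We have $1\le\nu(Z)\le\codim Z$, so $\kappa(Z)\le2n$.

\begin{example}
The vertex of a cone over a Calabi--Yau manifold has $\kappa=n+1$. A Hilbert modular cusp has $\kappa=2n$. Both values agree with the explicit metrics known in these cases.
\end{example}

The next proposition is the connectedness argument of \cite{K}, applied to $X$ itself.

\begin{proposition}\label{conn}
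A maximal lc center $Z$ has a unique lc place if and only if $\nu(Z)=1$.
\end{proposition}

\begin{proof}
If an lc stratum has image $Z$, then every lc place containing it has image $Z$, by maximality. So $\nu(Z)\ge2$ gives two places.

Conversely, take a log resolution containing at least two places with image $Z$. The union of all lc places has connected fibers over $X$ \cite[Theorem 5.48]{KM}. Its fiber over a general point of $Z$ meets exactly the places with image $Z$. Hence two of them meet over that point, and some component of their intersection dominates $Z$.
\end{proof}

\subsection{Extracting one place}

\begin{proposition}\label{extract}
Let $F$ be an lc place with center $Z$. There are a normal variety $X'$, a projective birational morphism $X'\to X$, and an ideal $\mfa$ with cosupport $Z$, such that $F$ is a divisor on $X'$ and $\mfa\,\OO_{X'}=\OO_{X'}(-kF)$ for some $k\ge1$.
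\end{proposition}

\begin{proof}
Take a $\QQ$-factorial dlt modification $(Y',\Gamma)\to X$ on which $F$ appears. It is obtained by running the program of \cite[Theorem 1.34]{Ko} from a log resolution containing $F$; this program contracts no lc place.

We use \cite[Theorem 1.1]{Bi}; see also \cite[Theorem 1.6]{HX}. In the birational case it says that if $(Y',B+A)$ is lc, with $A,B$ effective, $A$ $\QQ$-Cartier and $K_{Y'}+B+A\sim_{\QQ}0$ over $X$, then $(Y',B)$ has a good minimal model over $X$. Take $A=F$ and $B=\Gamma-F$. Since $K_{Y'}+B\sim_{\QQ}-F$ over $X$, the divisor $-F$ has an ample model $X'$ over $X$.

Let $F'$ be the pushforward of $F$ to $X'$, and let $\mfa=\{f:\ord_Ff\ge k\}$ with $k$ sufficiently divisible. Then $\mfa\,\OO_{X'}=\OO_{X'}(-kF')$. As $\mfa$ has cosupport $Z\ne\emptyset$, we have $F'\ne0$.
\end{proof}

\section{Estimates on tubes}

\subsection{The Monge--Amp\`ere mass of a tube}

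\begin{lemma}\label{mass}
Let $A\subset X$ be a subvariety of codimension at least $c$, where $1\le c\le n$. Let $u_1,\dots,u_n$ be bounded $\theta$-psh functions on $X$. Suppose that $u_j+\delta_jr_A$ is constant on $\{r_A<T\}$, where $1\ge\delta_1\ge\dots\ge\delta_n\ge0$. Then
\[
\int_{\{r_A\ge T\}}\bigwedge_j(\theta+dd^cu_j)\le C\big(\delta_1\cdots\delta_c+e^{-T/C}\big).
\]
\end{lemma}

\begin{proof}
On a log resolution $Y$ of the ideal defining $r_A$ we have $dd^c(-r_A)=\beta+[D]$, where $\beta$ is smooth and $D$ is an effective real divisor lying over $A$. The product has total mass $\int\theta^n$, and it equals $\bigwedge(\theta+\delta_j\beta)$ on $\{r_A<T\}$. So the integral in question is
\[
\int_Y\Big(\theta^n-\bigwedge_j(\theta+\delta_j\beta)\Big)+\int_{\{r_A\ge T\}}\bigwedge_j(\theta+\delta_j\beta).
\]
The second term is $O(e^{-T/C})$, since the integrand is a bounded form on $Y$. For $1\le l<c$ we have $\int_Y\beta^l\theta^{n-l}=-\int_D\beta^{l-1}\theta^{n-l}=0$, because $n-l>\dim A$. Hence the first term is $O(\delta_1\cdots\delta_c)$.
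\end{proof}

\subsection{Subsolutions at a given depth}
Let $W\subsetneq N$ be a union of lc centers, possibly empty. Let $N'$ be the union of the lc centers not contained in $W$, and let $\kappa'$ be the maximum of $\kappa(Z)$ over these centers.

\begin{lemma}\label{sub}
For every $R\ge1$ there is a continuous $\frac\theta2$-psh function $v_R$ on $X$, with $-1\le v_R\le0$, such that
\[
\big(\tfrac\theta2+dd^cv_R\big)^n\ge C^{-1}R^{-\kappa'}e^{-r_W}\mu\qquad\text{on }U\cap\{r_{N'}\le R\}.
\]
\end{lemma}

We use the uniform form of Ko\l odziej's theorem \cite{Kol} given in \cite[Theorem A]{DGG}. Let $\Theta$ be a K\"ahler form on a compact $n$-fold, and let $\tau$ be a probability measure with $L^p$ density for some $p>1$. Suppose that $\int e^{-\alpha w}d\tau\le A$ for all $\Theta$-psh functions $w$ with $\sup w=0$. Then $(\Theta+dd^cw)^n=(\int\Theta^n)\,\tau$ has a continuous solution whose oscillation is bounded in terms of $n,\alpha,A$ only.

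\begin{proof}
Let $\pi:Y\to X$ be a log resolution that also resolves the ideals defining $r_W$ and $r_{N'}$. Fix $y\in\pi^{-1}(\overline U)$ and a small coordinate polydisc $P$ around it. By \eqref{mu},
\[
\pi^*(e^{-r_W}\mu)\asymp\rho\prod_{i\le k}|z_i|^{-2}\,d\lambda\qquad\text{on }P.
\]
Here $z_1,\dots,z_k$ define the lc places through $y$ whose centers are not contained in $W$. The function $\rho$ depends only on the other coordinates and lies in $L^p$ for some $p>1$.

Let $S$ be the stratum $z_1=\dots=z_k=0$ and put $Z=\pi(S)$. If $k=0$, then $S=Y$ and $Z=X$. If $k\ge1$, then $Z$ is an lc center. It is not contained in $W$, because $\pi^{-1}(W)$ consists of other components of the normal crossing divisor. Put $d=\dim Z$ and $c=n-d$. In both cases
\begin{equation}\label{ck}
c+k\le\kappa'.
\end{equation}
On $\{r_{N'}\le R\}$ we have $|z_i|\ge e^{-C_0R}$ for $i\le k$. Let $\sigma_R$ be the restriction of $R^{-k}\pi^*(e^{-r_W}\mu)$ to the part of $P$ where these inequalities hold. Its mass is at most $C$.

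Choose regular functions $g=(g',g'')$, with values in $\CC^d\times\CC^c$, on an affine neighborhood of $\pi(y)$, so that $g$ and $g'|_Z$ are dominant. We also write $g$ for $g\circ\pi$. On $\PP^d\times\PP^c$ put $\Theta_R=\omega'+\omega''/R$, where $\omega',\omega''$ are the Fubini--Study forms.

\emph{Step 1.} We claim that, for some $\alpha>0$ independent of $R$,
\begin{equation}\label{skoda}
\int e^{-\alpha\,w\circ g}\,d\sigma_R\le C\qquad\text{if $w$ is $\Theta_R$-psh and }\sup w=0.
\end{equation}
Write $w=w'+w''$, where $w'$ is the average of $w$ over $\PP^c$. Then $w'$ is $\omega'$-psh and $w'\le0$. On almost every fiber $\PP^c$, the function $Rw''$ is $\omega''$-psh with mean zero. Hence $Rw''\le C$, which gives $\sup w'\ge-C$. By Skoda's uniform integrability theorem on the fibers,
\begin{equation}\label{fiber}
\int_{\PP^d\times\PP^c}e^{-\alpha_0Rw''}\,\omega'^d\wedge\omega''^c\le C .
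\end{equation}
By Cauchy--Schwarz it suffices to treat $w'$ and $w''$ separately.

The map $g'$ has rank $d$ at some point of $S\cap P$. After shrinking $P$ in the first $k$ directions, the image of each slice $\{(z_1,\dots,z_k)=\text{const}\}$ contains a fixed ball in $\CC^d$. The supremum of $w'$ on that ball is at least $-C$. So the restrictions of $w'\circ g'$ to the slices form a relatively compact family of quasi-psh functions. Skoda's theorem and H\"older's inequality give $\int e^{-\alpha w'\circ g'}\rho\,d\lambda\le C$ on each slice. Integrating in $z_1,\dots,z_k$ gives the bound for $w'$.

Let $J$ be the Jacobian of $g$ on $P$. By \eqref{fiber} and a change of variables, $\int_Pe^{-\alpha_0Rw''\circ g}|J|^2d\lambda\le C$. A small negative power of $|J|$ is integrable. So H\"older's inequality gives $\int_Pe^{-\alpha Rw''\circ g}\rho\,d\lambda\le C$ for small $\alpha$. Since $\sigma_R\le e^{CR}\rho\,d\lambda$, H\"older's inequality with exponent $R$ yields
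\[
\int e^{-\alpha w''\circ g}d\sigma_R\le C\Big(\int e^{-\alpha Rw''\circ g}d\sigma_R\Big)^{1/R}\le C .
\]
This proves \eqref{skoda}.

\emph{Step 2.} Let $\tau$ be the probability measure proportional to $g_*\sigma_R+\omega'^d\wedge\omega''^c$. It has $L^p$ density for some $p>1$, because $g$ is generically finite. By Step 1 and the theorem quoted above, the equation $(\Theta_R+dd^cw)^n=(\int\Theta_R^n)\tau$ has a continuous solution with $|w|\le C$.

Add to $w$ the standard potential of $\Theta_R$ on $\CC^n$ and compose with $g$. We obtain a psh function $v$ near $\pi(y)$ with $|v|\le C$. Since $\int\Theta_R^n\asymp R^{-c}$, \eqref{ck} gives
\[
(dd^cv)^n\ge C^{-1}R^{-c}\pi_*\sigma_R\ge C^{-1}R^{-\kappa'}e^{-r_W}\mu\quad\text{on }\pi(P)\cap\{r_{N'}\le R\}.
\]

\emph{Step 3.} Take affine coordinates $\xi$ centered at $\pi(y)$. We may assume that $\pi(P)\subset\{|\xi|<\eta\}$ and that $|v|\le C$ on $\{|\xi|\le2\eta\}$. Let $q$ be a smooth function on $X$ that equals $A(|\xi|^2-2\eta^2)$ on the larger ball, with $A$ large. Put $\tilde v=\max(v,q)-q$ on that ball and $\tilde v=0$ elsewhere. Then $|\tilde v|\le C$ and $\tilde v$ is $C\theta$-psh. Moreover $C\theta+dd^c\tilde v\ge dd^cv$ on $\pi(P)$.

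Finitely many polydiscs $P$ cover $\pi^{-1}(\overline U)$. Add the corresponding functions $\tilde v$, multiply by a small constant, and subtract a constant.
\end{proof}

\subsection{A mean value inequality}
Let $Z$ be an lc center and $\nu=\nu(Z)$. Choose a log resolution $Y$ with an lc stratum $S$ of codimension $\nu$ and image $Z$. Let $F$ be the lc place obtained by blowing up $S$. Take $X'$ and $\mfa$ from Proposition \ref{extract}, and define $r=r_Z$ using $\mfa$.

\begin{lemma}\label{mean}
There are $\gamma\in(0,1)$ and $R_0$ with the following property. Let $p\in U\setminus\Sigma$ and $R=r(p)\ge R_0$. Let $u\le0$ be $\theta$-psh on $\{r>\gamma R/2\}$ and continuous off $\Sigma$, with $u(p)>-a$. Then
\[
\mu\big(\{r\ge\gamma R,\ u\ge-K\}\big)\ge C^{-1}R^{\nu},
\]
where $K>0$ depends on $a$ but not on $p$ or $u$.
\end{lemma}

\begin{proof}
The variety $X'$ and the blow-up of $S$ are isomorphic near a dense Zariski open subset $F^\circ\subset F$. Shrink $F^\circ$ so that each of its points lies over a chart $(z_1,\dots,z_\nu,\zeta)$ of $Y$ with these properties: the $z_i$ define the places containing $S$, no other $E_j$ meets the chart, and the ratios $z_i/z_1$ are units at the point.

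\emph{Step 1.} We first move $p$ close to $F^\circ$. Near any point of $F\subset X'$, let $t$ be an equation of $kF$, so that $r=-\lambda_0\log|t|^2+O(1)$. Complete $t$ to a system of parameters. This gives a finite surjective map $(t,h):V\to\Delta\times\Delta^{n-1}$ from a neighborhood of the point onto a polydisc. Since $\dim(F\setminus F^\circ)\le n-2$, there is a closed ball $B\subset\Delta^{n-1}$ such that the preimage of $\{0\}\times B$ is a compact subset of $F^\circ$.

Finitely many preimages of half-size polydiscs cover $F$. As $F$ is the whole preimage of $Z$, the point $p$ lies in one of them when $R_0$ is large. By continuity we may assume that its image is outside the branch locus.

Let $\psi\le0$ be a bounded potential of $\theta$ on $V$. For $h\in\Delta^{n-1}$, let $\hat u(h)$ be the maximum of $u+\psi$ on the fiber over $(t(p),h)$. On these fibers $r=R+O(1)$. So $\hat u$ is a nonpositive psh function off the branch locus, and it extends across it. The sub-mean value inequality, composed with an automorphism of $\Delta^{n-1}$, gives
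\[
\int_B\hat u\,d\lambda\ge C\,\hat u(h(p))\ge-C(a+1).
\]
Hence there is a point $p'$ over $\{t(p)\}\times B$ with $u(p')\ge-C(a+1)$.

For large $R$, the point $p'$ is close to a fixed compact subset of $F^\circ$. Thus $p'=(z',\zeta')$ lies in one of finitely many of the above charts of $Y$, with $\zeta'$ in a fixed compact set. Moreover $-\log|z_i'|=\lambda_1R+O(1)$ for all $i$, with a constant $\lambda_1>0$.

\emph{Step 2.} For a small fixed $\eta>0$, consider the map from the unit polydisc
\[
\Psi(w)=\big(z_1'e^{\lambda_1Rw_1/2},\dots,z_\nu'e^{\lambda_1Rw_\nu/2},\ \zeta'+\eta(w_{\nu+1},\dots,w_n)\big).
\]
Since $\mfa$ vanishes on $S$, its image lies in $\{r\ge\gamma R\}$ for a fixed $\gamma\in(0,1)$. By the sub-mean value inequality, the mean of $u\circ\Psi$ is at least $u(p')-C$. As $u\le0$, we get $u\circ\Psi\ge-K$ on at least half of the polydisc, with $K=C(a+1)$.

A disc of radius $\lambda_1R/2$ in the variable $\log z_i$ has area comparable to $R^2$, and it covers each point of $\CC^*$ at most $CR$ times. Therefore, by \eqref{mu},
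\[
\Psi_*(d\lambda)\le CR^{-\nu}\prod_{i\le\nu}|z_i|^{-2}d\lambda\le CR^{-\nu}\mu .
\]
The lemma follows.
\end{proof}

\section{Proofs of the main results}

We first prove the two bounds on the potential.

\begin{proposition}\label{upper}
For every lc center $Z$ we have $\vp\le-\kappa(Z)\log r_Z+C$ on $U$.
\end{proposition}

\begin{proof}
Use the notation of Lemma \ref{mean}, and put $c=\codim Z$. For $T\ge1$ let
\[
M_T=\sup_{U\setminus\Sigma}\big(\vp+\kappa(Z)\log\min(r,T)\big).
\]
This is finite because $\vp$ is bounded above. It suffices to bound $M_T$ independently of $T$.

Choose $p$ at which the function exceeds $M_T-1$, and put $R=r(p)$. If $R$ is at most a fixed constant, we are done. So assume that $R$ is large. On $\{r\ge\gamma R/2\}$ we have $\min(r,T)\ge\frac\gamma2\min(R,T)$. Hence
\[
u:=\vp-\vp(p)-C_1\le0\quad\text{on }\{r\ge\gamma R/2\},\qquad C_1=1+\kappa(Z)\log(2/\gamma).
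\]
Apply Lemma \ref{mean} with $a=C_1+1$. The set $G=\{r\ge\gamma R,\ u\ge-K\}\setminus\Sigma$ satisfies
\begin{equation}\label{low}
\int_G\omega^n=\int_Ge^\vp\mu\ge C^{-1}e^{\vp(p)}R^{\nu}.
\end{equation}

Now put $b=(K+2)\big(3-4r/(\gamma R)\big)$. This function is $\theta$-psh for large $R$. It is positive where $r\le\gamma R/2$ and at most $-K-2$ where $r\ge\gamma R$. Define
\[
\tilde u=b\ \text{ on }\{r\le\gamma R/2\},\qquad \tilde u=\max(u,b,-K-1)\ \text{ on }\{r\ge\gamma R/2\}.
\]
Then $\tilde u$ is bounded and $\theta$-psh on $X$, and $\tilde u=u$ near $G$. Lemma \ref{mass}, with all $\delta_j=4(K+2)/(\gamma R)$, gives
\[
\int_G\omega^n\le\int_{\{r\ge\gamma R/2\}}\MA(\tilde u)\le CR^{-c}.
\]
With \eqref{low}, this yields $\vp(p)+\kappa(Z)\log R\le C$. Hence $M_T\le C$.
\end{proof}

\begin{proposition}\label{lower}
With $W,N',\kappa'$ as in Lemma \ref{sub}, we have $\vp\ge-\kappa'\log r_{N'}-r_W-C$ on $U$.
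\end{proposition}

\begin{proof}
Write $r=r_{N'}$. For $0<\ep\le1$ put
\[
f=\vp+\kappa'\log r+r_W+\ep r,\qquad \ell=\inf_{U\setminus N}f .
\]
Since $r_N\le C(r+r_W)$, property (a) shows that $f\to+\infty$ along $N$. So $\ell$ is finite. We show that $\ell\ge-C$; letting $\ep\to0$ then finishes the proof.

Choose $p$ with $f(p)<\ell+1$, and put $R=r(p)$ and $s=r/R$. Let
\[
b=v_{5R}-\kappa'\log R-\kappa'(s-1)-r_W-\ep r .
\]
By \eqref{ra}, $\theta+dd^cb\ge\frac\theta2+dd^cv_{5R}$. Also
\[
\vp-b=f+\kappa'(s-1-\log s)-v_{5R},
\]
and the last two terms are nonnegative. Thus the open set $G=\{\vp<b+\ell+2\}\subset U\setminus N$ contains $p$. On $G$ we have $f<\ell+2$ and $s-1-\log s<2$, hence $s<5$.

The function $\vp$ is bounded below on $\partial U$. So we may assume that $\ell$ is negative enough for $G$ to be relatively compact in $U\setminus N$. On $G$, Lemma \ref{sub} gives
\[
\MA(\vp)=e^\vp\mu\le e^{\ell+2+\kappa'}R^{-\kappa'}e^{-r_W}\mu\le Ce^{\ell}\MA(b).
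\]
Both $\vp$ and $b$ are bounded near $\overline G$. The comparison principle therefore gives $\int_G\MA(b)\le\int_G\MA(\vp)$. These integrals are finite and positive, so $Ce^\ell\ge1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
The inequalities are Proposition \ref{upper} and Proposition \ref{lower} with $W=\emptyset$. For optimality, choose $Z$ with $\kappa(Z)=\kappa$. Take a germ of a curve through a point of $Z$ that is not contained in $\Sigma$. Along it, $r_Z$ and $r_N$ are comparable and tend to infinity. So $\vp=-\kappa\log r_N+O(1)$ on this curve.
\end{proof}

For the gradient estimate we need a maximum principle on the open manifold $U\setminus\Sigma$. Write $\Delta=\tr_\omega dd^c$.

\begin{lemma}\label{max}
Let $H$ be smooth on $\overline U\setminus\Sigma$, with $H\le Cr_\Sigma$. Suppose that $H<H_0$ on $\partial U$, and that $\Delta H\ge1$ wherever $H>H_0$. Then $H\le H_0$.
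\end{lemma}

\begin{proof}
Put $r=r_\Sigma$ and let $T$ be large. Fix a smooth function $\chi\ge0$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $\eta_T=\chi(r/T)$ and $A_T=\{T\le r\le2T\}$. We claim that
\begin{equation}\label{flux}
\int|\Delta\eta_T|\,\omega^n\le CT^{-2}\log T .
\end{equation}

Take a smooth convex nondecreasing function $\beta$ with $\beta(s)=s$ for $s\ge-\frac12$, constant for $s\le-3$, and with $\beta',\beta''>0$ on $[-2,-1]$. Then $u_1=T\beta(-r/T)$ is bounded and $\theta$-psh, and
\[
\theta+dd^cu_1=\theta+\beta'\,dd^c(-r)+T^{-1}\beta''\,i\partial r\wedge\bar\partial r .
\]
By \eqref{ra}, it follows that $\pm dd^c\eta_T\le CT^{-1}(\theta+dd^cu_1)$ on $A_T$.

By Theorem \ref{main1}, $|\vp|<K:=C\log T$ on $U\cap\{r\le3T\}$. Let $b=K(3-4r/T)$. Define $u_2=b$ on $\{r\le T/2\}$ and $u_2=\max(\vp,b,-K)$ on $\{r\ge T/2\}$. Then $u_2$ is bounded and $\theta$-psh on $X$, and it equals $\vp$ near $A_T$.

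Since $X$ is normal, $\codim\Sigma\ge2$. Apply Lemma \ref{mass} on $\{r\ge T/2\}$, with $c=2$, $\delta_1=1$ and $\delta_j=4K/T$ for $j\ge2$. It gives
\[
\int_{A_T}(\theta+dd^cu_1)\wedge\omega^{n-1}\le CT^{-1}\log T .
\]
This proves \eqref{flux}.

The function $H_+=\max(H-H_0,0)$ vanishes near $\partial U$. As a distribution, $\Delta H_+$ is at least the indicator function of $\{H>H_0\}$. Since $H_+\le CT$ on $A_T$,
\[
\int_{\{H>H_0\}}\eta_T\,\omega^n\le\int H_+\Delta\eta_T\,\omega^n\le CT^{-1}\log T .
\]
Letting $T\to\infty$ shows that the open set $\{H>H_0\}$ is empty.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
The center $Z$ is maximal. Let $W$ be the union of all the other lc centers, so that $x\notin W$, $N'=Z$ and $\kappa'=\kappa(Z)$. Propositions \ref{upper} and \ref{lower} give (1). More precisely, for a suitable constant $C_1$ the functions
\[
\underline u=-\kappa(Z)\log r_Z-2r_W-C_1,\qquad u=\vp-\underline u
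\]
satisfy
\begin{equation}\label{u}
r_W\le u\le2r_W+C .
\end{equation}
By \eqref{ra}, $\theta+dd^c\underline u\ge\frac12\theta+i\partial\log r_Z\wedge\bar\partial\log r_Z$. In what follows, norms and traces are taken with respect to $\omega$. We obtain
\begin{equation}\label{lapu}
\Delta u\le n-\tfrac12\tr\theta-|\partial\log r_Z|^2 .
\end{equation}
We shall estimate
\[
Q=1+m\tr\theta+m^2|\partial\vp|^2 .
\]

\emph{Step 1: a Bochner inequality.} Give $L=mK_X$ the metric $(\omega^n)^{-m}$, whose curvature is $m\omega$. The section $\sigma=(\sigma_j)$ of $L^{\oplus(M+1)}$ has $|\sigma|^2=e^{-m\vp}$. A direct computation gives $|\sigma|^2+|\nabla\sigma|^2=Qe^{-m\vp}$.

The left side is the squared norm of the $1$-jet of $\sigma$. This jet is a holomorphic section of $(J^1L)^{\oplus(M+1)}$, where the Chern connection is used to split $J^1L$ smoothly and orthogonally as $L\oplus(\Omega^1\otimes L)$. The second fundamental form of the splitting is a constant multiple of $\omega$, so it is parallel. The trace of the curvature of $\Omega^1$ is given by $\mathrm{Ric}\,\omega=-\omega$. Hence the trace of the curvature of $J^1L$ is bounded in terms of $m$ and $n$.

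It follows that $\Delta\log(Qe^{-m\vp})\ge-C$. Since $\Delta\vp=n-\tr\theta$,
\begin{equation}\label{boch}
\Delta\log Q\ge-C-m\tr\theta .
\end{equation}

\emph{Step 2: rough growth.} By (a) and \eqref{mu}, $\omega^n\ge e^{-Cr_\Sigma}\theta^n$. Together with (b), this gives
\[
e^{-Cr_\Sigma}\theta\le\omega\le e^{Cr_\Sigma}\theta .
\]
Also $|\vp|\le Cr_\Sigma$. Apply the interior gradient estimate for the Poisson equation on coordinate balls of radius $e^{-Cr_\Sigma}$, in a resolution that is an isomorphism off $\Sigma$. It gives $|\partial\vp|\le e^{Cr_\Sigma}$. Thus $\log Q\le Cr_\Sigma$.

\emph{Step 3: the maximum principle.} From the definition of $r_W$, there is $B>0$ with $|\partial r_W|^2\le Ce^{Br_W}\tr\theta$. Put
\[
P=\tr\theta+|\partial u|^2+|\partial\log r_Z|^2 .
\]
Since $\vp=u+\underline u$ and $r_W\le u$, we have $Q\le1+Ce^{Bu}P$. Let $A=\max(2m+2,B+1)$ and
\[
H=\log Q-Au+e^{-u}.
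\]
By \eqref{lapu} and \eqref{boch},
\begin{align*}
\Delta H&=\Delta\log Q-(A+e^{-u})\Delta u+e^{-u}|\partial u|^2\\
&\ge e^{-u}P-C\ \ge\ C^{-1}e^{-(B+1)u}Q-C\ \ge\ C^{-1}e^{H}-C .
\end{align*}
By Step 2, $H\le Cr_\Sigma$. So Lemma \ref{max} applies with a large $H_0$ and shows that $H$ is bounded above. With \eqref{u}, this gives
\begin{equation}\label{Q}
Q\le Ce^{2Ar_W}\qquad\text{on }U\setminus\Sigma .
\end{equation}
The function $r_W$ is bounded near $x$, so (2) follows.

Finally, along a path converging to $x$ we have $\vp\to-\infty$, while $|d\vp|_\omega$ stays bounded. Hence the path has infinite length.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{complete}}]
Every lc center $Z$ is maximal, and \eqref{Q} bounds $Q$ away from any neighborhood of the other centers. As the centers are disjoint, $Q$ is bounded on all of $U\setminus\Sigma$. Hence $\dist_\omega(p_0,p)\ge C^{-1}|\vp(p)-\vp(p_0)|$. Proposition \ref{upper} gives $\vp\le-\log r_N+C$, which proves the inequality. In case (L) the singular point is the only lc center, and the last formula is Theorem \ref{main2}(1).
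\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{unique}}]
A general point of $Z$ lies on no other lc center. By Theorem \ref{main2}(1), the exponent there is $c+\nu(Z)$. Now apply Proposition \ref{conn}.
\end{proof}

\end{document}
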